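# Monomer Confinement in Planar Dimer Models via Fredholm Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider dimer models on planar graphs whose Kasteleyn operator has a spectral gap at zero. The graph need not be bipartite, and neither the graph nor the weights need be periodic. We prove that a mod 2 Fredholm index decides the behaviour of monomers: their pair correlation decays exponentially when the index is 0 and has long-range order when it is 1. We also prove that the index is the modulus of the Chern number of the Kasteleyn operator, which can therefore only be 0 or ±1.

## 1 Introduction

Dimer correlations on a planar graph are Pfaffians of fixed size in the inverse Kasteleyn matrix [1]. Monomer correlations, introduced by Fisher and Stephenson [2], are harder. Removing two vertices changes the Kasteleyn signs along a path between them, so the relevant Pfaffian grows with their distance. On the square lattice the correlation decays like the inverse square root of the distance [2, 3, 4].

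Interest in other lattices was renewed by the resonating valence bond phase of the triangular quantum dimer model [5]. There one asks whether monomers are *confined*, meaning that their correlation decays exponentially, or *deconfined*, meaning that it does not decay at all. Fendley, Moessner and Sondhi found deconfinement on the triangular lattice numerically [6]. It was proved for separations along a lattice axis, using block Toeplitz determinants, by Basor and Ehrhardt [7], and refined by Basor and Bleher [8]. The kagome and Fisher lattices can be treated through Ising variables [9, 10], and the Fisher lattice shows both behaviours, depending on the weights. Hence exponential decay of dimer correlations does not decide the question, and neither does the absence of a bipartition. For general planar graphs there is a Pfaffian formula for monomers on the boundary [11]. We know of no earlier theorem which decides confinement in the bulk of a general graph, even a periodic one.

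A Kasteleyn matrix $K$ is real and skew, so $iK$ is a Majorana Hamiltonian. When such a Hamiltonian is gapped, a flux $\pi$ binds an odd number of zero modes exactly if the Chern number is odd [12, 13, 14]. Related fermionic pictures have been used for Ising models [15] and for triangular dimers [16]. A Majorana Hamiltonian can have any Chern number. However, the Kitaev-type models studied on planar graphs with Kasteleyn's flux pattern, periodic [17] or amorphous [18], show only the values $0$ and $\pm1$.

In this paper we decide confinement for all gapped planar dimer models of bounded geometry, and we prove that no other Chern numbers occur. The idea is that a monomer is a flux together with a deleted vertex. The squared correlation of two such defects is a determinant, and locality splits it into one factor for each defect:
$$\text{correlation}^2\;\approx\;a(D)\,a(D').$$
A factor vanishes exactly when a certain skew-adjoint Fredholm operator has a kernel. The Atiyah–Singer mod 2 index [19] forces a kernel either for the monomer or for the bare flux, which gives the upper bounds. An index cannot exclude a kernel, so the lower bound needs the positivity of the weights, which enters through path switching. Positivity on branched covers of the plane then bounds the Chern number. That step is related to the use of enlarged fundamental domains to constrain spectral curves in [20].

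The gap is essential to our arguments. We prove nothing about critical models, or about disorder strong enough to leave only a mobility gap.

Section 2 gives the definitions, the two theorems and some consequences. Section 3 proves the theorems. The thermodynamic limit, the locality estimates and a planar construction are in the appendix.

## 2 Setting and main results

Let $G=(V,E)$ be an infinite connected simple graph drawn in the plane with non-crossing polygonal edges. We assume that every face is bounded by a simple cycle and has diameter at most 1, and that every unit disc contains at most $N$ vertices. The edges have weights $0\le w_e\le W$. The weight $w(\omega)$ of a matching is the product of its edge weights. For $T\subset V$, $\chi_T$ is the corresponding projection in $\ell^2(V)$.

**Gapped models.** Fix a *Kasteleyn orientation*, that is, one in which every face has an odd number of clockwise edges. For an edge $e$ directed from $u$ to $v$, set $K_{uv}=-K_{vu}=w_e$. All other entries of $K$ are zero. Two Kasteleyn orientations give operators conjugate by a diagonal matrix of signs.

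**Definition 2.1.** The model is *gapped* if $\|K\psi\|\ge\Delta\|\psi\|$ on $\ell^2(V)$ for some $\Delta>0$.

We assume this throughout. In the periodic case it means that the determinant of the Bloch matrix has no zero on the unit torus. The constants $C,c,\mu>0$ depend only on $N,W,\Delta$, and on a radius $r$ where one appears.

**Monomers and visons.** A *domain* $\Lambda$ is the subgraph formed by a simple cycle $\partial\Lambda$ and everything inside it. We use exhaustions $(\Lambda_n)$ of $G$ such that
$$|\partial\Lambda_n|\,e^{-\varepsilon\operatorname{dist}(0,\partial\Lambda_n)}\to0\qquad\text{for all }\varepsilon>0.\tag{2.1}$$
For example, take the union of the faces meeting the open disc of radius $n$ and fill in its holes.

For $T\subset\Lambda\setminus\partial\Lambda$, let $Z_\Lambda(T)$ be the total weight of the matchings of $\Lambda$ which avoid $T$ and cover all other vertices of $\Lambda\setminus\partial\Lambda$. The boundary is open: its vertices may or may not be covered.

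**Definition 2.2.** For $|T|$ even, the *monomer correlation* is
$$M(T):=\lim_{n\to\infty}Z_{\Lambda_n}(T)/Z_{\Lambda_n}(\varnothing).$$

By Lemma 3.1, the limit exists and does not depend on the exhaustion. In particular there is a limiting measure on perfect matchings $\omega$ of $G$. It satisfies $\mathbb P(F\subset\omega)=w(F)M(V(F))$ for each finite matching $F$ with vertex set $V(F)$.

If $\gamma$ is the set of edges crossed by a dual path between faces $f$ and $f'$, the *vison correlation* is
$$\mathcal V(f,f'):=\big|\mathbb E\,(-1)^{|\omega\cap\gamma|}\big|.$$

**Defects.** Let $\Phi$ be a finite set of faces. We obtain $K^\Phi$ from $K$ by reversing edges so that exactly the faces in $\Phi$ violate the Kasteleyn rule. For instance, one may reverse along dual paths from these faces to infinity. Different choices are conjugate by signs. When $|\Phi|$ is even we reverse only finitely many edges.

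**Definition 2.3.** A *defect* is a pair $D=(\Phi,T)$ of finite sets of faces and vertices. We set
$$K_D:=\chi_{V\setminus T}K^\Phi\chi_{V\setminus T}+\chi_T.$$
For $|\Phi|$ even, $K_D-K$ has finite rank, and we set $\mathcal D(D):=\det(K_DK^{-1})$.

**The topological invariants.** For real skew-adjoint Fredholm operators, the dimension of the kernel mod 2 is constant along norm-continuous paths. Hence it is unchanged by compact real skew-adjoint perturbations. These facts are from [19]; short proofs in an equivalent formulation are in the appendix of [21].

By Proposition 3.2(a), $K^{\{f\}}$ is Fredholm for every face $f$. We define
$$\mathcal N:=\dim\ker K^{\{f\}}\bmod 2\ \in\{0,1\}.$$
Moving $f$ is a finite-rank perturbation, so $\mathcal N$ does not depend on $f$.

Next let $H:=iK$ and $P:=\chi_{(-\infty,0)}(H)$. Choose a point $p$ inside a face, and let $U$ be multiplication by $e^{i\arg(x-p)}$. The *Chern number* is [22]
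$$\nu:=\operatorname{ind}(PUP+1-P).$$

**Main results.**

**Theorem 2.4.** *For every gapped model there is a function $m:V\to[0,C]$ such that*
$$|M(u,v)-m(u)m(v)|\le Ce^{-\mu|u-v|}\qquad(u\ne v).\tag{2.2}$$

1. *If $\mathcal N=0$, then $m\equiv0$, so monomers are confined.*
2. *If $\mathcal N=1$, then every disc of radius $C$ contains a vertex with $m(u)\ge c$, so monomers are deconfined. Moreover, $\mathcal V(f,f')\le Ce^{-\mu\operatorname{dist}(f,f')}$.*

**Theorem 2.5.** *For every gapped model, $|\nu|=\mathcal N$.*

**Remark 2.6.** One cannot ask for $m>0$ everywhere. If the only edge of positive weight at some vertex leads to $u$, then $m(u)=0$.

The function $m$ is unique. Indeed, for $\mathcal N=1$, $m(u)^2$ is the limit of $M(u,v)M(u,v')/M(v,v')$ as the three points separate with $m(v),m(v')\ge c$. So $m$ inherits the translation symmetries of the weighted graph.

### 2.1 Discussion of consequences

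**Stability and computation.** Along a uniformly continuous path of gapped weights, $K^{\{f\}}$ is a norm-continuous path of Fredholm operators. Hence the gap must close between a confined and a deconfined model.

For a periodic operator with Bloch matrix $K(z_1,z_2)$, it is known that $(-1)^\nu$ is the sign of $\prod_{z_1,z_2=\pm1}\operatorname{Pf}K(z_1,z_2)$ [23]. Four finite Pfaffians therefore decide confinement.

If $G$ is bipartite, the sublattice sign conjugates $P$ to $\bar P$. Then $\nu=-\nu$, and monomers are confined.

**Odd unit cells.** The next statement is a classical analogue of the Lieb–Schultz–Mattis constraint.

**Corollary 2.7.** *Suppose a gapped weighted graph is invariant under a lattice of translations with an odd number $n$ of vertices per cell. Then monomers are deconfined.*

*Proof.* A translate of a Kasteleyn orientation is again one. So the two generating translations lift to signed permutations $T_1,T_2$ which preserve the orientation and commute with $K$. Their commutator is a constant sign, because $G$ is connected.

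If that sign were $+1$, there would be a periodic Kasteleyn orientation. Counting clockwise edges on the quotient torus would show that its numbers of faces and edges have the same parity. Euler's formula would then make $n$ even. Hence $T_1T_2=-T_2T_1$, which is half a flux quantum per cell.

For this flux, the Diophantine equation of [24] says that the trace of $P$ per cell lies in $\nu/2+\mathbb Z$. That trace is $n/2$, since $\bar P=1-P$. So $\nu$ is odd. ∎

**The triangular lattice.** Take weights $w_1,w_2,w_3>0$ in the three lattice directions. Then $K=\sum_jw_j(T_j-T_j^*)$, where the $T_j$ are signed translations by three vectors with sum zero. The Kasteleyn rule on the two kinds of triangle gives $T_3T_2T_1=-T_3T_1T_2=\pm1$. So the $T_j$ anticommute pairwise, and their squares commute and have product $-1$. Writing $T_j^2=e^{i\varphi_j}$, we get
$$-K^2=\sum_j2w_j^2(1-\cos\varphi_j),\qquad\varphi_1+\varphi_2+\varphi_3\equiv\pi\pmod{2\pi}.$$
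The model is therefore gapped. By Corollary 2.7 and Remark 2.6, $M(u,v)$ converges exponentially fast to a positive constant, the same in every direction.

For unit weights the formula gives $\Delta=\sqrt3$. Changing each weight by at most $\delta$ changes $K$ by at most $6\delta$ in norm. So monomers are deconfined for *arbitrary* weights with $\sup_e|w_e-1|<\sqrt3/6$.

**Double dimers.** The union of two independent samples $\omega,\omega'$ consists of doubled edges, loops and possibly infinite paths. The index also decides whether these components are small.

**Corollary 2.8.** *If $\mathcal N=0$, two vertices $u,v$ lie in the same component with probability at most $Ce^{-\mu|u-v|}$.*

*If $\mathcal N=1$, let $r$ be given and let $f,f'$ be sufficiently distant faces. With probability at least $1/3$, there is an infinite component or a loop of diameter greater than $r$ around $f$ or $f'$.*

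The proof is in Section 4.4.

## 3 Confinement and index proofs

We first express the correlations as determinants. For a finite set $T$, choose a face incident to each of its vertices. Let $\Phi_T$ be the set of faces chosen an odd number of times.

**Lemma 3.1.** *We have $Z_\Lambda(\varnothing)>0$ for every domain. Moreover, for $|\Phi|$ even:*

*(a) If $|T|$ is even, then $M(T)$ exists and $M(T)^2=\mathcal D(\Phi_T,T)$.*

*(b) If $|T|$ is even, then $0\le\mathcal D(\Phi,T)\le M(T)^2$. If $|T|$ is odd, then $\mathcal D(\Phi,T)=0$.*

*(c) For a finite matching $F$ and $\gamma$ joining $f$ to $f'$,*
$$\big(\mathbb E\,(-1)^{|\omega\cap\gamma|}1_{F\subset\omega}\big)^2=w(F)^2\,\mathcal D(\{f,f'\},V(F)).$$

*(d) For finite $B\subset V$, $\ \det\big((K^\Phi+\chi_B)K^{-1}\big)=\sum_{T\subset B}\mathcal D(\Phi,T)$.*

*(e) If finitely many positive weights are replaced by other positive numbers, $K$ stays invertible.*

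The second input is that distant defects decouple.

**Proposition 3.2.** *For every $r\ge1$ there is $R=R(r)\ge r$ with the following properties. Let $D=(\Phi,T)$ and $D'=(\Phi',T')$ be defects contained in the discs of radius $r$ about $p$ and $p'$. Let $B,B'$ be the sets of vertices within distance $R$ of $p,p'$.*

*(a) The operator $K_D+\chi_B$ is invertible. In particular, $K_D$ is Fredholm, and a vector in its kernel is determined by its restriction to $B$.*

*(b) There is a number $a(D)\in[0,C]$, determined by $D,p,r$, which vanishes exactly when $\ker K_D\ne0$. If $|\Phi|+|\Phi'|$ is even and $\ell:=|p-p'|\ge10R$, then*
$$|\mathcal D(D\cup D')-a(D)a(D')|\le Ce^{-\mu\ell},\tag{3.1}$$
$$\det\big((K_{D\cup D'}+\chi_{B\cup B'})K^{-1}\big)\ge c.\tag{3.2}$$

These two statements are proved in Sections 4.1 and 4.2. The index tells us which factors in (3.1) must vanish.

**Lemma 3.3.** *For $D=(\Phi,T)$ we have $\dim\ker K_D\equiv\mathcal N|\Phi|+|T|\pmod2$.*

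*Proof.* The skew operator $\chi_{V\setminus T}K^\Phi\chi_{V\setminus T}$ has a kernel of dimension $\dim\ker K_D+|T|$. Up to conjugation by signs, it is a finite-rank perturbation of $K$ if $|\Phi|$ is even, and of $K^{\{f\}}$ if $|\Phi|$ is odd. ∎

To pass from clusters of monomers to single monomers we use path switching, a device familiar from monomer–dimer theory [25].

**Lemma 3.4.** *Let $S,S'$ be disjoint sets of odd size, and let $T=S\cup S'$. Then*
$$M(T)\le\sum_{u\in S,\ v\in S'}M(u,v)\,M(T\setminus\{u,v\}).$$

*Proof.* Take matchings counted by $Z_\Lambda(T)$ and $Z_\Lambda(\varnothing)$. Their symmetric difference consists of alternating cycles and alternating paths. Each path ends in $T$ or on $\partial\Lambda$, and each vertex of $T$ is an endpoint.

If some path joins a vertex $u\in S$ to a vertex $v\in S'$, select it. Otherwise, since both sets are odd, there are paths from some $u\in S$ and some $v\in S'$ to $\partial\Lambda$. In that case select both.

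Exchange the two matchings along the selected paths. This preserves the product of the weights and gives a pair counted by $Z_\Lambda(T\setminus\{u,v\})Z_\Lambda(u,v)$. For fixed $u,v$ the map is injective, because repeating the exchange undoes it. Sum over all pairs, divide by $Z_\Lambda(\varnothing)^2$ and take the limit. ∎

*Proof of Theorem 2.4.* Let $D_u:=(\{f_u\},\{u\})$, where $f_u$ is a face incident to $u$. Set $m(u):=a(D_u)^{1/2}$, using $p=u$ and $r=1$.

For $|u-v|\ge10R(1)$, the bound (2.2) follows from Lemma 3.1(a), (3.1) and the inequality $|\sqrt s-\sqrt t|\le\sqrt{|s-t|}$. At smaller distances, $M(u,v)^2$ is a determinant of bounded size with bounded entries, so (2.2) holds after enlarging $C$.

If $\mathcal N=0$, Lemma 3.3 gives $\ker K_{D_u}\ne0$. Hence $m\equiv0$.

Now let $\mathcal N=1$. Lemma 3.3 gives
$$a(\{f\},S)=0\qquad\text{whenever }|S|\text{ is even}.\tag{3.3}$$
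Taking $S=\varnothing$, the bound on $\mathcal V$ follows from Lemma 3.1(c) and (3.1).

It remains to bound $m$ from below. Fix a point $p$, and a point $p'$ at a large distance $\ell$ from it. Let $f,f'$ be faces whose closures contain these points, and let $B,B'$ be as in Proposition 3.2 with $r=1$. By (3.2) and Lemma 3.1(d),
$$\sum_{S\subset B,\ S'\subset B'}\mathcal D(\{f,f'\},S\cup S')\ge c.$$
The number of terms is bounded independently of $\ell$. By (3.3) and (3.1), applied with $r=R(1)$, every term with $|S|$ or $|S'|$ even is $O(e^{-\mu\ell})$. So for large $\ell$ some term with both sets odd is bounded below. Lemma 3.1(b) then gives $M(S\cup S')\ge c$, with a new constant $c$.

Apply Lemma 3.4 to these sets. The factors $M(T\setminus\{u,v\})$ are bounded, by Lemma 3.1(a) and (3.1) with $r=R(1)+1$. Hence $M(u,v)\ge c$ for some $u\in B$ and $v\in B'$, with $c$ independent of $\ell$. For large $\ell$, (2.2) gives $m(u)m(v)\ge c/2$. Since $m(v)\le C$, this bounds $m(u)$ from below. ∎

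We turn to the Chern number. Fix $p$ inside a face $f$. Let $2\pi\alpha_{uv}$ be the increment of $\arg(\cdot-p)$ along the edge from $v$ to $u$, and insert a flux $\theta$ by setting
$$(H_\theta)_{uv}:=iK_{uv}\,e^{i\theta\alpha_{uv}}.\tag{3.4}$$
The difference $H_\theta-H$ is compact, and $H_\pi$ is conjugate to $iK^{\{f\}}$ by a diagonal unitary. Also,
$$H_{\theta+2\pi}=UH_\theta U^*,\qquad\overline{H_\theta}=-H_{-\theta}.\tag{3.5}$$
Along a path of compact perturbations from an invertible $H$ to $UHU^*$, the spectral flow equals $\operatorname{ind}(PUP+1-P)$ up to a conventional sign [14, 26]. So the flow of $H_\theta$ over $[0,2\pi]$ is $\pm\nu$.

We will show that all of this flow occurs at $\theta=\pi$. To remove accidental kernels, we first modify the graph near $p$. The construction is in Section 4.3.

**Lemma 3.5.** *There is a connected plane graph $\hat G$ avoiding $p$, with a Kasteleyn orientation, which agrees with $G$ on and outside the boundary of some domain. Give the edges inside that domain real weights $x\in\mathbb R^q$, and define $\hat H_\theta(x)$ as in (3.4). Then:*

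*(a) For each $\theta\notin\pi+2\pi\mathbb Z$, the operator $\hat H_\theta(x)$ is invertible for an open dense set of $x$.*

*(b) We have $\dim\ker\hat H_\pi(x)=\mathcal N$ for an open dense set of $x$.*

Call $x$ *positive* if all its entries are positive. Let
$$\mathcal A:=\{2\pi j/k:\ j\in\mathbb Z,\ k\text{ odd}\},$$
which is dense in $\mathbb R$.

**Lemma 3.6.** *The operator $\hat H_\theta(x)$ is invertible for every $\theta\in\mathcal A$ and every positive $x$.*

*Proof.* Let $k$ be odd. Lift $\hat G$, with its weights and orientation, to the $k$-fold cover of the plane branched at $p$. This cover is again a plane. Every face except the central one is a copy of a face of $\hat G$. The central face has $k$ times an odd number of clockwise edges. So the lifted orientation is a Kasteleyn orientation.

Decomposing under the deck group, the lifted operator $\tilde K(x)$ is unitarily equivalent to
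$$\bigoplus_{j=0}^{k-1}-i\hat H_{2\pi j/k}(x).$$
None of these angles is $\pi$. By Lemma 3.5(a), $\tilde K(x_0)$ is invertible for some positive $x_0$. Lemma 3.1(e) applies to the cover, as noted in Section 4.1. It shows that $\tilde K(x)$ is invertible for all positive $x$. ∎

*Proof of Theorem 2.5.* The path $\hat H_\theta(x)$ satisfies (3.5). It differs by finite rank from $H_\theta\oplus1$, where the identity acts on the new vertices. Join these two paths by a straight-line homotopy. The contributions at $\theta=0$ and $\theta=2\pi$ cancel, since they are conjugate by $U$. Hence, for positive $x$, the flow of $\hat H_\theta(x)$ over $[0,2\pi]$ is $\pm\nu$.

The set of positive $x$ is connected. By Lemma 3.6 and homotopy invariance, the flow between any two points of $\mathcal A$ is therefore the same for all positive $x$.

Let $\theta_0\in[0,2\pi]\setminus\{\pi\}$. By Lemma 3.5(a), some positive $x$ makes $\hat H_\theta(x)$ invertible for all $\theta$ near $\theta_0$. So the flow between points of $\mathcal A$ near $\theta_0$ is zero. By compactness, the flow over $[0,\pi-s]$ and $[\pi+s,2\pi]$ vanishes whenever $\pi\pm s\in\mathcal A$. Thus $\pm\nu$ is the flow over $[\pi-s,\pi+s]$, and we may take $s$ arbitrarily small.

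Evaluate this flow at a positive $x$ as in Lemma 3.5(b). If $\mathcal N=0$, the operator is invertible near $\pi$ and the flow is zero. If $\mathcal N=1$, exactly one eigenvalue $\lambda(\theta)$ lies near zero for $\theta$ near $\pi$. By (3.5), $\lambda(\pi+s)=-\lambda(\pi-s)$, and by Lemma 3.6 these values are non-zero. The flow is then $\pm1$. ∎

## 4 Appendix

### 4.1 The thermodynamic limit

We use two facts of Kasteleyn [1] about finite connected plane graphs.

- If every bounded face has an odd number of clockwise edges, then the number of clockwise edges of a simple cycle is congruent mod 2 to one plus the number of enclosed vertices.
- Suppose every cycle in the symmetric difference of two perfect matchings has an odd number of clockwise edges. Then all terms of the Pfaffian have the same sign.

For a face whose boundary is not a simple cycle, edges are counted along its boundary walk.

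We also use the Combes–Thomas estimate [27]. Let $A$ be invertible, with bounded off-diagonal entries supported on the edges. Conjugation by $e^{\mu\rho}$, for a bounded 1-Lipschitz function $\rho$, changes $A$ by $O(\mu)$ in norm. Hence
$$|(A^{-1})_{uv}|\le2\|A^{-1}\|e^{-\mu|u-v|}\qquad\text{for }\mu\le c\min(1,\|A^{-1}\|^{-1}).\tag{4.1}$$

*Proof of Lemma 3.1.* Let $I$ be the set of vertices of $\Lambda\setminus\partial\Lambda$. The rows of $K$ indexed by $I$ are linearly independent, and they are rows of the Kasteleyn matrix of $\Lambda$. Extend them to a basis of the row space of that matrix. In a skew matrix, the principal submatrix on a row basis is non-singular. Its Pfaffian therefore has a non-zero term, which is a matching covering $I$. Thus $Z_\Lambda(\varnothing)>0$.

*Closing the boundary.* Boundary monomers preserve the Pfaffian structure [11]. We implement them with Fisher triangles [28]. Let $b_1,\dots,b_L$ be the vertices of $\partial\Lambda$ in cyclic order. Outside $\Lambda$, draw triangles $t_il_ir_i$, edges $t_ib_i$, and edges $r_il_{i+1}$ for $i<L$. If the total number of vertices is odd, attach one more vertex to $r_L$. Give all new edges weight 1 and call the result $\Lambda^+$. Extend the Kasteleyn orientation one new face at a time, and call the resulting matrix $K^+$.

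For even $T\subset I$, a matching counted by $Z_\Lambda(T)$ extends uniquely to a perfect matching of $\Lambda^+\setminus T$. Indeed, $t_ib_i$ must be used exactly when $b_i$ is uncovered. Each triangle must have an odd number of its three outer edges used. This determines the edges $r_il_{i+1}$ successively, and with them the inner edges. The last triangle closes correctly because the total number of vertices is even. In particular, $|\operatorname{Pf}K^+|=Z_\Lambda(\varnothing)$.

Let $O$ consist of $\partial\Lambda$ and the new vertices, and let $g^+:=(K^+)^{-1}$. For distinct $y,z\in O$, a perfect matching of $\Lambda^+\setminus\{y,z\}$ restricts to a matching counted by $Z_\Lambda(\varnothing)$. This restriction is injective, since it determines which edges $t_ib_i$ are used and the chain of triangles has no even cycle. Hence
$$|g^+_{yz}|=\frac{|\operatorname{Pf}K^+_{\Lambda^+\setminus\{y,z\}}|}{|\operatorname{Pf}K^+|}\le1\qquad(y,z\in O).\tag{4.2}$$

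*Convergence of the inverse.* Let $J:\ell^2(\Lambda^+)\to\ell^2(V)$ restrict to $\Lambda$ and extend by zero. With $Y:=KJ-JK^+$ we have
$$Jg^+=K^{-1}J+K^{-1}Yg^+.$$
The entry $Y_{uz}$ vanishes unless $z\in O$ and $u$ is on or adjacent to $\partial\Lambda$. Also $\sum_{u,z}|Y_{uz}|\le C|\partial\Lambda|$. By (4.1), for $u\in I$ and any vertex $y$ of $\Lambda^+$,
$$|g^+_{uy}-(K^{-1}J)_{uy}|\le C|\partial\Lambda|\,e^{-\mu\operatorname{dist}(u,\partial\Lambda)}\max_{z\in O}|g^+_{zy}|.$$
First take $y\in O$. By (4.2) and (2.1), $\max_{y\in O}|g^+_{uy}|\to0$ along the exhaustion, for each fixed $u$. Next take a fixed vertex $y=v$ and use the skew symmetry of $g^+$. This gives $g^+_{uv}\to(K^{-1})_{uv}$.

Consequently, for any matrix $X$ with finitely many non-zero entries,
$$\det\big((K+X)K^{-1}\big)=\lim_{n\to\infty}\frac{\det(K_n^++X)}{Z_{\Lambda_n}(\varnothing)^2}.\tag{4.3}$$

*The five claims.* Take $X=K_D-K$ with $D=(\Phi,T)$. The numerator in (4.3) is then the square of a signed sum over the perfect matchings of $\Lambda_n^+\setminus T$.

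Suppose $\Phi=\Phi_T$. A cycle in the symmetric difference of two such matchings encloses an even number of vertices outside $T$. It encloses a vertex of $T$ exactly when it encloses the face chosen for that vertex. So after the reversals it has an odd number of clockwise edges, and all signs agree. This proves (a).

For general $\Phi$, the triangle inequality gives (b). When $|T|$ is odd there are no perfect matchings.

For (c), reverse the edges of $\gamma$ and collect the terms of the Pfaffian which contain $F$. Their sum is $\pm w(F)$ times the Pfaffian with $V(F)$ deleted.

Claim (d) follows from (4.3) by expanding the numerator in principal minors.

In (e), the right side of (4.3) is the limit of a squared ratio of partition functions. That ratio is at least $\prod_e\min(1,w'_e/w_e)>0$, where the product is over the changed edges. ∎

The proof of (e) used only a connected plane graph with bounded degrees and weights, a Kasteleyn orientation, an invertible $K$, and (4.1) together with (2.1). It therefore applies to the covers in Lemma 3.6. There we use the preimages of the $\Lambda_n$, and measure distances after projecting to the base.

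### 4.2 Locality of defects

*Proof of Proposition 3.2.* Consider a disc which meets no face or vertex of $D$. Every cycle in this disc contains an even number of reversed edges. So, on the disc, $K_D$ agrees with $K$ up to conjugation by signs.

*Invertibility.* Choose a partition of unity $\sum_j\eta_j^2=1$ on the plane, with supports in discs of radius $L$, such that
$$\sum_j|\eta_j(u)-\eta_j(v)|^2\le CL^{-2}|u-v|^2.$$
Then $\sum_j\|[K_D,\eta_j]\psi\|^2\le CL^{-2}\|\psi\|^2$.

Set $R:=r+2L+1$. If the disc of $\eta_j$, enlarged by 1, avoids $D$, then $\|K_D\eta_j\psi\|\ge\Delta\|\eta_j\psi\|$. Otherwise $\eta_j\psi$ is supported in $B$. Summing over $j$,
$$\|\psi\|^2\le\|\chi_B\psi\|^2+2\Delta^{-2}\|K_D\psi\|^2+CL^{-2}\|\psi\|^2.$$
Fix $L$ so that the last term can be absorbed on the left.

Let $A:=K_D+\chi_B$ and $\phi:=(A+s)\psi$, with $s\ge0$. Since $K^\Phi$ is skew,
$$\operatorname{Re}\langle\psi,\phi\rangle\ge\|\chi_B\psi\|^2+s\|\psi\|^2.$$
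Thus $s\|\psi\|\le\|\phi\|$ and $\|\chi_B\psi\|^2\le\|\psi\|\|\phi\|$. Also $\|K_D\psi\|\le2\|\phi\|+\|\chi_B\psi\|$. Inserting these bounds above gives $(1+s)\|\psi\|\le C\|\phi\|$. The adjoint satisfies the same estimate, so $A+s$ is invertible. This proves (a), and (4.1) gives
$$|((A+s)^{-1})_{uv}|\le C(1+s)^{-1}e^{-\mu|u-v|}\qquad(s\ge0).\tag{4.4}$$
The same proof gives (4.4) for $K$, for $A':=K_{D'}+\chi_{B'}$ and for $A'':=K_{D\cup D'}+\chi_{B\cup B'}$.

*Comparison.* Suppose two of these four operators agree, up to conjugation by signs, on the disc of radius $t$ about $u$. By the resolvent identity and (4.4), their resolvents have diagonal entries at $u$ which differ by at most $C(1+s)^{-2}e^{-\mu t}$. After the conjugation, the same holds for all entries within a bounded distance of $u$.

Define
$$\rho(u):=\int_0^\infty\big[((K+s)^{-1})_{uu}-((A+s)^{-1})_{uu}\big]\,ds,$$
and define $\rho',\rho''$ from $A',A''$ in the same way. The comparison gives
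$$|\rho(u)|+|\rho''(u)-\rho'(u)|\le Ce^{-\mu|u-p|},$$
$$|\rho'(u)|+|\rho''(u)-\rho(u)|\le Ce^{-\mu|u-p'|}.$$
Hence the sums of $\rho,\rho',\rho''$ over $V$ are bounded. At each $u$, use the bound for the more distant of $p,p'$. After decreasing $\mu$, this yields
$$\sum_u|\rho''(u)-\rho(u)-\rho'(u)|\le Ce^{-\mu\ell}.\tag{4.5}$$

*Factorization.* The function $s\mapsto\det\big((A''+s)(K+s)^{-1}\big)$ is real and non-zero on $[0,\infty)$, and it tends to 1 at infinity. Integrating its logarithmic derivative gives
$$\det(A''K^{-1})=\exp\sum_u\rho''(u).$$
This proves (3.2). Since $K_{D\cup D'}=A''-\chi_{B\cup B'}$, we also get
$$\mathcal D(D\cup D')=e^{\sum_u\rho''(u)}\det\big(1-\chi_{B\cup B'}(A'')^{-1}\chi_{B\cup B'}\big).\tag{4.6}$$
The last determinant has bounded size and bounded entries. Its blocks between $B$ and $B'$ are $O(e^{-\mu\ell})$. Its diagonal blocks agree with those formed from $A$ and $A'$, up to conjugation by signs and an error $O(e^{-\mu\ell})$.

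Set
$$a(D):=e^{\sum_u\rho(u)}\,\big|\det(1-\chi_BA^{-1}\chi_B)\big|.$$
This vanishes exactly when $K_D=A-\chi_B$ has a kernel. Since $\mathcal D\ge0$, (3.1) follows from (4.5) and (4.6). ∎

**Remark 4.1.** The invertibility argument works with phases in place of signs. So $H_\theta+i\chi_B$ is invertible for every $\theta$, where $B$ is the set of vertices within distance $R(1)$ of $p$.

### 4.3 Removing accidental kernels

*Proof of Lemma 3.5.* We first remove the kernels with signed, non-planar edges, and then restore planarity.

*Extra arcs.* Take $B$ as in Remark 4.1. Draw an extra arc between each pair of vertices of $B$. At each vertex of $B$, also draw a loop winding once around $p$. We place these curves in general position, avoiding $p$.

An arc with a real coefficient contributes to the operator as in (3.4). A loop with coefficient $y$ contributes the diagonal term $iye^{i\theta}-iye^{-i\theta}=-2y\sin\theta$. We choose the coefficients according to $\theta$.

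- If $\theta\in2\pi\mathbb Z$, set them all to zero. The operator is then invertible.
- If $\theta\notin\pi\mathbb Z$, the loops realize $H_\theta+\tau\chi_B$ for any real $\tau$. The polynomial $\det\big((H_\theta+\tau\chi_B)(H_\theta+i\chi_B)^{-1}\big)$ equals 1 at $\tau=i$. So some real $\tau$ gives an invertible operator.
- If $\theta=\pi$, the arcs realize $K^{\{f\}}+\varepsilon Y$ for any real skew matrix $Y$ on $B$. Let $P_0$ project onto $\ker K^{\{f\}}$. By Proposition 3.2(a), $P_0YP_0$ can be any skew form on this kernel. Choose one of nullity $\mathcal N$. The Schur complement onto the kernel is $\varepsilon P_0YP_0+O(\varepsilon^2)$. So for small $\varepsilon\ne0$ the perturbed kernel has dimension at most $\mathcal N$.

*Removing crossings.* We use two moves. The second is a signed crossover of the kind used for matchgates [29].

1. Replace an arc by a path of three arcs along the same curve.
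2. Suppose short arcs $13$ and $24$ cross once, with endpoints in the cyclic order $1,2,3,4$. Replace them by new vertices $y,z$ and edges $1y,\,2y,\,yz,\,z3,\,z4,\,14,\,23$. These can be drawn without crossings in a small disc avoiding $p$.

Each move adds two adjacent vertices $y,z$. Give the edge $yz$ coefficient 1 and eliminate $y,z$ by a Schur complement, which preserves the dimension of the kernel. For each path $uyzv$, the elimination produces a term of the form (3.4). Its phase is that of the path, and its coefficient is, up to sign, the product of the coefficients of $uy$ and $zv$.

In the first move we can therefore reproduce the old arc. In the second, the paths $1yz3$ and $2yz4$ reproduce the old arcs. The terms from $1yz4$ and $2yz3$ are cancelled by suitable coefficients on $14$ and $23$, which carry the same phases.

Use the first move to isolate all crossings and to remove loops and parallel edges. Then use the second move at every crossing. The result is a connected plane graph $\hat G$ which does not depend on $\theta$. It has an even number of new vertices, and it agrees with $G$ on and outside the boundary of some domain $\Lambda$ containing $p$.

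*The orientation.* Keep the orientation of $G$ on and outside $\partial\Lambda$. Using a spanning tree of the dual graph inside $\Lambda$, orient the inner edges so that all inner faces but one obey the Kasteleyn rule.

Let $e$ and $v$ be the numbers of inner edges and vertices of $\hat G$. We added an even number of vertices, so $\partial\Lambda$ has $1+v$ clockwise edges mod 2. The clockwise counts of the inner faces thus sum to $e+1+v$ mod 2. By Euler's formula, this is the parity of the number of inner faces. Hence the last face also obeys the rule. Changes of orientation are absorbed into the signs of $x$.

*Genericity.* Fix $\theta$. We have found a real $x_0$ for which the kernel of $\hat H_\theta(x_0)$ is trivial in case (a), and has dimension at most $\mathcal N$ in case (b). Let $Q$ project onto that kernel. The polynomial
$$x\mapsto\det\big((\hat H_\theta(x)+Q)(\hat H_\theta(x_0)+Q)^{-1}\big)$$
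equals 1 at $x_0$, so it is non-zero on an open dense set. On that set, $\dim\ker\hat H_\theta(x)\le\operatorname{rank}Q$. This proves (a).

For (b), the parity of $\dim\ker\hat H_\pi(x)$ does not depend on $x$, by stability of the mod 2 index. It equals $\mathcal N$, as one sees by choosing $x$ to reproduce $H_\pi$. ∎

### 4.4 Double dimers

*Proof of Corollary 2.8.* Let $\mathcal N=0$, and work first in $\Lambda_n$. Suppose distant vertices $u,v$ lie in one component. Let $aa'$ and $bb'$ be the edges of $\omega$ which cover them. We label these so that an alternating path joins $a$ to $b$, beginning and ending with edges of $\omega'$.

Delete $aa'$ and $bb'$ from $\omega$, and exchange the two matchings along this path. For fixed $a,a',b,b'$, this is an injection into pairs of matchings with monomers at $\{a',b'\}$ and $\{a,b\}$. Restrict to paths in a bounded region, let $n\to\infty$, and then let the region grow. The connection probability is at most
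$$W^2\sum M(a,b)M(a',b').$$
The sum has boundedly many terms, and each is exponentially small by Theorem 2.4.

Now let $\mathcal N=1$, and let $\gamma$ join $f$ to $f'$. Set $\sigma:=(-1)^{|\omega\cap\gamma|+|\omega'\cap\gamma|}$. Let $h$ be $-1$ raised to the number of loops of diameter at most $r$ around $f$ or $f'$.

The function $h$ is a polynomial of bounded size in the indicators of edges near $f$ and $f'$. A matching among those edges covers an even number of vertices near each face. Hence Lemma 3.1(c), (3.1) and (3.3) show that $\mathbb E[\sigma h]\to0$ as $\operatorname{dist}(f,f')\to\infty$.

A loop crosses $\gamma$ an odd number of times exactly when it separates $f$ from $f'$. So $\sigma h=1$ outside the event in the corollary. That event therefore has probability at least $(1-\mathbb E[\sigma h])/2$, which exceeds $1/3$ for distant faces. ∎
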